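\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\g{\mathfrak{g}}
\def\NN{\mathcal{N}}
\def\PP{\mathcal{P}}
\def\RR{\mathcal{R}}
\def\BB{\mathcal{B}}
\def\JJ{\mathcal{J}}
\def\bu{\mathbf{u}}
\def\bl{\mathbf{l}}
\def\bv{\mathbf{v}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\diag{\operatorname{diag}}
\def\dist{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\par\smallskip}

\title{The $L^2$ problem for AKNS systems of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we determine the symmetry classes of $n\times n$ AKNS systems in which every $L^2$ potential has bounded solutions for almost every spectral parameter, answering a question of Muscalu, Tao and Thiele. They are the Lie algebras whose commutators have purely imaginary diagonal, and they include the $n$-wave systems of every signature. In these classes we prove a nonlinear Carleson theorem in the form of an endpoint jump inequality. The proof uses no trace formula. It also gives an almost everywhere stability theorem for pseudo-unitary recursions whose coefficients have square summable differences.
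\end{abstract}

\maketitle

\section{Introduction}

The multipliers associated to simplexes, studied by Muscalu, Tao and Thiele in \cite{mtt}, come from the AKNS system
\begin{equation}\label{akns}
\psi'=i\lambda D\psi+N(x)\psi,\qquad x\in\R .
\end{equation}
Here $D=\diag(d_1,\dots,d_n)$ has distinct real entries, and the potential $N$ is an $n\times n$ matrix with zero diagonal. Question 2.1 of \cite{mtt} asks whether $N\in L^2$ forces all solutions to be bounded for almost every real $\lambda$. For Schr\"odinger operators with potentials in $L^p$, $p<2$, Christ and Kiselev \cite{ck} proved the analogous statement by summing the Picard series. When $p=2$ the individual terms of that series are unbounded \cite{mtt-counter}.

Earlier work at $p=2$ is of two kinds. For triangular $N$ the series terminates, and one can use Carleson's theorem \cite{carleson} and its multi-linear and variational extensions \cite{mtt-bi}, \cite{osttw}, \cite{dmt}. For the $2\times2$ Dirac system one has instead a nonlinear Plancherel identity, of the type used by Deift and Killip \cite{dk}. A Cantor group model of this case was solved in \cite{mtt-cantor}. Poltoratski treated pointwise convergence for real potentials in \cite{p1} (see \cite{bn} for a pointer to a revised argument), and obtained weak type bounds under additional restrictions in \cite{p2}. Denisov \cite{denisov} showed that the phase of the solutions can diverge on a set of positive measure. We know of no earlier $L^2$ result for full matrices of size $n\geq3$.

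To state ours, let $T_I(\lambda)$ be the matrix which carries $\psi(s)$ to $\psi(t)$, where $I=[s,t]$. Let $K$ be the group of diagonal unitary matrices, and put
$$\rho(T):=\log\big(1+\dist(T,K)\big),$$
with the distance taken in the operator norm. Then $\rho(TT')\leq\rho(T)+\rho(T')$ and $\|T\|\leq e^{\rho(T)}$. Let $\NN_\delta(\lambda)$ be the supremum of the number of non-overlapping intervals $I$ with $\rho(T_I(\lambda))>\delta$.

A symmetry class of systems (\ref{akns}) is given by a real Lie algebra $\g$ of complex $n\times n$ matrices which contains $iD$. By a \emph{$\g$-potential} we mean a function $N\in L^2(\R;\g)$ with zero diagonal. Our main result is the following dichotomy.

\begin{theorem}\label{main}
{\rm (a)} Suppose that $[Y,Y']$ has purely imaginary diagonal for all $Y,Y'\in\g$. Then for every $\g$-potential and every $\delta>0$,
\begin{equation}\label{jump}
\int_\R\NN_\delta(\lambda)\,d\lambda\leq C_{\g,D}\,(\delta^{-2}+\delta^{-1})\,\|N\|_2^2 .
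\end{equation}
For almost every $\lambda$ all solutions of {\rm(\ref{akns})} are bounded on $\R$, and
\begin{equation}\label{asymp}
T_{[0,x]}(\lambda)=k(x,\lambda)\big(T_\infty(\lambda)+o(1)\big)\qquad(x\to\infty)
\end{equation}
with $k(x,\lambda)\in K$ and $T_\infty(\lambda)$ invertible.

{\rm (b)} In the opposite case there is a $\g$-potential for which {\rm(\ref{akns})} has an unbounded solution at every real $\lambda$.
\end{theorem}

Part (a) applies whenever $N^*=-\Sigma N\Sigma$ for a diagonal matrix $\Sigma$ of signs, for every $n$ and every position of the signs. Part (b) shows that the question has a negative answer if no symmetry is imposed. The right side of (\ref{jump}) also bounds the measure of $\{\lambda:\sup_I\rho(T_I(\lambda))>\delta\}$, which is the weak type maximal inequality. We make no claim about the phases $k(x,\lambda)$; by \cite{denisov} they cannot in general be replaced by $e^{i\lambda Dx}$.

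Even the linear case of (\ref{jump}) seems to be new. It is an endpoint, at the variation exponent $r=2$, of the $L^2$ theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite{osttw}, which requires $r>2$.

\begin{corollary}\label{linear}
For $f\in L^2(\R)$ let $\NN_\delta f(\lambda)$ be the supremum of the number of non-overlapping intervals $I$ with $|\int_If(x)e^{i\lambda x}dx|>\delta$. Then $\sup_{\delta>0}\|\delta\,(\NN_\delta f)^{1/2}\|_2\leq C\|f\|_2$.
\end{corollary}

Since the proof uses no exact identity, it also works when the dependence on $\lambda$ is only analytic.

\begin{theorem}\label{stability}
Let $\Sigma$ be an invertible Hermitian matrix. Let $A_1,A_2,\dots$ be bounded holomorphic matrix functions on a complex neighbourhood $\mathcal U$ of an open interval $\mathcal I$, with $A_m^*\Sigma A_m=\Sigma$ on $\mathcal I$. Assume that $A_m\to A$ uniformly and that
$$\sum_m\ \sup_{\mathcal U}\|A_{m+1}-A_m\|^2<\infty .$$
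Assume that for $\lambda\in\mathcal I$ exactly $p$ eigenvalues of $A(\lambda)$ lie on the unit circle, that they are simple, and that no two of them have constant ratio. Then for almost every $\lambda\in\mathcal I$ the recursion $\psi_m=A_m(\lambda)\psi_{m-1}$ has a $p$-dimensional space of solutions whose nonzero elements are bounded and bounded away from zero.
\end{theorem}

For instance, consider the Schr\"odinger equation on a strip,
$$\psi_{m+1}+\psi_{m-1}+(H_0+V_m)\psi_m=\lambda\psi_m .$$
Here $H_0$ and $V_m$ are Hermitian, $H_0$ has simple eigenvalues $\mu_j$, $V_m\to0$, and $\sum\|V_{m+1}-V_m\|^2<\infty$. For almost every $\lambda$ the theorem gives two bounded solutions for each $j$ with $|\lambda-\mu_j|<2$. Applied to transfer matrices over unit intervals, it gives two bounded solutions on the half-line of $(-1)^r\psi^{(2r)}+V\psi=\lambda^{2r}\psi$ for real $V\in L^2$ and almost every $\lambda$. The case $r=1$ is the $L^2$ Schr\"odinger conjecture discussed in \cite{mtt}.

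The proof is self-contained and does not use Carleson's theorem. We count jumps by stopping times, as in the inequalities of L\'epingle and Bourgain \cite{bourgain}, and we bound the number of jumps of one size by a small multiple of the number of smaller jumps. Orthogonality comes from evaluating holomorphic functions along Brownian motion, in the tradition of \cite{bgs}. These functions are entries of triangular factorizations, as in the scattering theory of Beals and Coifman \cite{bc}. The orthogonality holds only up to cubic errors. That such errors can be afforded was observed in the model \cite{mtt-cantor}. We sum them over nested partitions, as in the theory of rough paths \cite{lyons}, and we keep the partitions balanced by the splitting rule for B-trees \cite{bm}.

Section 2 discusses examples and proves Theorem \ref{main}(b). In Section 3 we explain the idea in a Walsh model and reduce the remaining statements to the discrete Theorem \ref{model}. Section 4 studies the factorizations. Theorem \ref{model} is proved in Section 5, except for a Bessel type lemma, which occupies Section 6.

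\section{AKNS systems and their symmetries}

\step{The triangular case.}
Let $\g$ consist of the lower triangular matrices, let $n=k+1$, and let the only nonzero entries of $N$ be $N_{j+1,j}=f_j$. The corner entry of $T_{[s,t]}(\lambda)$ has the same modulus as
$$\int_{s<x_1<\dots<x_k<t}\ \prod_{j=1}^kf_j(x_j)\,e^{i\lambda(d_j-d_{j+1})x_j}\,dx_1\cdots dx_k .$$
By homogeneity, (\ref{jump}) therefore contains the weak type bound $L^2\times\dots\times L^2\to L^{2/k,\infty}$ for the non-degenerate maximal operators of \cite{mtt}. When $k=1$ we have $\rho(T_I)=\log(1+|b|)$, where $b$ is the above integral. Taking $\delta=\log2$ and rescaling $f_1$ gives Corollary \ref{linear}.

\step{The pseudo-unitary case.}
Let $\g=\{Y:Y^*\Sigma+\Sigma Y=0\}$ with $\Sigma=\diag(\pm1,\dots,\pm1)$. Every element of $\g$ has imaginary diagonal. These are the spectral problems of the $n$-wave interactions. If $d_1<d_2<d_3$ and $\Sigma=\diag(1,-1,1)$, which is the explosive three-wave case \cite{kaup}, the trace formulae involve only the two differences
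$$\frac{\|N_{12}\|_2^2}{d_2-d_1}-\frac{\|N_{13}\|_2^2}{d_3-d_1},\qquad
\frac{\|N_{23}\|_2^2}{d_3-d_2}-\frac{\|N_{13}\|_2^2}{d_3-d_1}.$$
No combination of them is definite. This is why we have to work without a Plancherel identity.

\step{Proof of Theorem \ref{main}(b).}
We use a chirp, the example behind \cite{mtt-counter}. The logarithm which it produces is a phase in \cite{denisov}, and here it becomes a modulus.

The map $Y\mapsto[iD,Y]$ is semisimple and preserves $\g$. Hence $\g$ is the direct sum of its diagonal elements and the space $\g_1$ of its off-diagonal elements, and this map is a bijection of $\g_1$. For $Y\in\g_1$ define $P_Y\in\g_1$ by $[iD,P_Y]=-Y$. The expression
$$[Y,P_{Y'}]_{jj}=\sum_{l\neq j}\frac{Y_{jl}Y'_{lj}+Y'_{jl}Y_{lj}}{i(d_j-d_l)}$$
is symmetric in $Y,Y'$. By hypothesis its real part is not always zero. By polarization we can fix $Y\in\g_1$ such that, with $P=P_Y$, the matrix $E:=\diag(YP)=\frac12\diag[Y,P]$ is not purely imaginary. Since $E$ has trace zero, $\gamma:=\max_j\Re E_{jj}>0$.

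Let $\lambda_0\in\R$, let $0<\eta\leq1$ satisfy $\eta\|E\|\leq1/4$, and let $S$ be large. On $[0,S]$ put
$$N(x)=\varepsilon\,e^{i\phi(x)D}Ye^{-i\phi(x)D},\qquad \phi(x)=\lambda_0x+\frac{x^2}{2S},\qquad\varepsilon^2S=\eta .$$
Then $\|N\|_2^2=\eta\|Y\|^2$. The function $w=e^{-i\phi D}\psi$ solves $w'=(i\mu D+\varepsilon Y)w$, where $\mu=\lambda-\lambda_0-x/S$. Suppose that $1/2\leq\lambda-\lambda_0\leq1$, and work on the interval $[0,x_\lambda]$ where $\mu\geq S^{-1/4}$. Solve $[iD,P_2]=E-YP$ and substitute $w=(1+\varepsilon P/\mu+\varepsilon^2P_2/\mu^2)\widetilde w$. This gives
$$\widetilde w'=\big(i\mu D+\varepsilon^2E/\mu+O(S^{-3/2}\mu^{-2})\big)\widetilde w .$$
The error has integral $O(S^{-1/4})$, and $\int_0^{x_\lambda}\varepsilon^2\mu^{-1}dx=\frac\eta4\log S+O(1)$. The fundamental matrix of the diagonal part and its inverse are $O(S^{1/16})$. So the error, conjugated by this matrix, still has integral $O(S^{-1/8})$. It follows that $\|T_{[0,x_\lambda]}(\lambda)\|\geq cS^{\gamma\eta/4}$ for large $S$.

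Now place such blocks one after another, with $\sum\eta_r<\infty$ and $\eta_r\log S_r\to\infty$, and let $\lambda_0$ take each value in $\frac12\Z$ infinitely often. Then $\sup_I\|T_I(\lambda)\|=\infty$ for every real $\lambda$. Since $|\det T_I|=1$, a bounded fundamental matrix would have a bounded inverse, and this supremum would be finite. \qed

\section{Models and the main reduction}

\step{The Walsh model.}
This paragraph is motivation and is not used later. Let $f=\sum c_mw_m$ be a finite Walsh series. For an interval $J$ of integers put $f_J=\sum_{m\in J}c_mw_m$, and let $\NN_\delta(\lambda)$ count disjoint $J$ with $|f_J(\lambda)|>\delta$. For $j=0,1,\dots$, choose each dyadic block of $2^j$ indices which contains such a $J$ disjoint from the blocks already chosen, and cut the index set at both ends of the block.

The choices at step $j$ are constant on dyadic intervals of length $2^{-j}$, and on such an interval the two sides of a new cut are orthogonal. Thus the final pieces $I$, which depend on $\lambda$, satisfy $\int\sum_I|f_I|^2=\|f\|_2^2$. There are at most $2\NN_\delta$ cuts, and $|f_J|\leq2\delta$ whenever $J$ is a proper subinterval of a piece. Hence
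$$4\delta\,\NN_{8\delta}\leq(3\NN_\delta)^{1/2}\Big(\sum_I|f_I|^2\Big)^{1/2}.$$
Integrating and taking the supremum in $\delta$ gives $\sup_\delta\delta^2\int\NN_\delta\leq768\|f\|_2^2$.

In the real problem the two sides of a cut are not orthogonal. We will make them so by moving a small constant from one side to the other.

\step{The discrete model.}
Call a closed subgroup $G\subseteq GL_n(\C)$ \emph{admissible} if every element of its Lie algebra has purely imaginary diagonal. Fix such a group, with $n\geq2$, and fix $0<\kappa<1$. Consider holomorphic matrix functions
$$A_m(z)=\Lambda_m(z)+B_m(z),\qquad\Lambda_m=\diag(e^{i\theta_{m,1}},\dots,e^{i\theta_{m,n}}),$$
on the disc $|z|<2$, with $\theta_{m,j}$ holomorphic. We assume that for real $z$ the $\theta_{m,j}(z)$ are real and $A_m(z)\in G$, and that on the whole disc
\begin{equation}\label{twist}
|\theta'_{m,j}|\leq\kappa^{-1},\qquad\Re(\theta'_{m,j+1}-\theta'_{m,j})\geq\kappa,\qquad\|B_m\|\leq\beta_m .
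\end{equation}
For an interval of integers $I=(s,t]$ put $|I|=t-s$ and $T_I=A_t\cdots A_{s+1}$. Define $\NN_\delta$ as before.

\begin{theorem}\label{model}
There are $\delta_*>0$ and $C$, depending only on $G$ and $\kappa$, such that if $\sup_m\beta_m\leq\delta_*$, then
$$\int_{-1/2}^{1/2}\NN_\delta(\lambda)\,d\lambda\leq C\delta^{-2}\sum_m\beta_m^2\qquad(0<\delta\leq\delta_*).$$
\end{theorem}

\step{Proof of Theorem \ref{main}(a).}
The algebra $[\g,\g]$ is algebraic \cite[Corollary 7.9]{borel}, so the corresponding connected matrix group is closed. Its product with the compact closure of $\{e^{itD}\}$, which normalizes it, is an admissible group $G$. The Lie algebra of $G$ contains $iD$ and $\g_1=[iD,\g]$.

Order the basis so that $d_1<\dots<d_n$. For small $h=2^{-j}$ put $A_m(z)=T_{[(m-1)h,mh]}(z/h)$. By Gronwall's inequality, (\ref{twist}) holds with $\theta_{m,j}(z)=d_jz$ and $\beta_m=C\int_{(m-1)h}^{mh}\|N\|$. Thus $\sum\beta_m^2\leq Ch\|N\|_2^2$. Apply Theorem \ref{model}, return to the variable $\lambda=z/h$, and let $h\to0$. Monotone convergence gives (\ref{jump}) for $\delta\leq\delta_*$.

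By continuity, any interval $I$ splits into some number $r$ of intervals with $\rho=\delta_*/2$ and a remainder with $\rho\leq\delta_*/2$. Then $\rho(T_I)\leq(r+1)\delta_*/2$. Consequently
$$\delta\,\NN_\delta\leq\delta_*\NN_{\delta_*/4}\quad(\delta\geq\delta_*),\qquad\sup_I\rho(T_I)\leq\delta_*(1+\NN_{\delta_*/4}).$$
The first inequality completes (\ref{jump}). The second, together with $|\det T_I|=1$, gives boundedness on $\R$.

Finally, for almost every $\lambda$ all the $\NN_\delta(\lambda)$ are finite, so $\rho(T_{[s,t]})\to0$ as $s,t\to\infty$. The orbits $KT_{[0,x]}$ are then Cauchy, which is (\ref{asymp}). \qed

\step{Proof of Theorem \ref{stability}.}
The spectrum of a matrix preserving $\Sigma$ is symmetric under $\zeta\mapsto1/\bar\zeta$, and its root spaces for $\zeta,\zeta'$ are $\Sigma$-orthogonal unless $\bar\zeta\zeta'=1$. Hence simple unimodular eigenvalues stay on the circle under small perturbations preserving $\Sigma$, and their eigenvectors satisfy $e^*\Sigma e\neq0$.

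Write the $p$ eigenvalues as $e^{i\theta_j(\lambda)}$. Outside a discrete set of points $\lambda_0$ the numbers $\theta_j'(\lambda_0)$ are distinct. Fix such a point and order these numbers increasingly. It suffices to work in a small disc centred at $\lambda_0$, for $m\geq m_0$ with $m_0$ large. All norms below are supremum norms on this disc.

Choose a basis consisting of the $p$ eigenvectors of $A(\lambda_0)$ and a basis of the sum of its other root spaces. Apply the corresponding Riesz projections of $A_m(z)$, and divide each of the first $p$ resulting vectors $e(z)$ by $(\pm e(\bar z)^*\Sigma e(z))^{1/2}$. We obtain holomorphic invertible matrices $S_m$ with $\|S_{m+1}-S_m\|\leq C\|A_{m+1}-A_m\|$ and
$$S_m(\bar z)^*\Sigma S_m(z)=\Sigma_0\oplus\Sigma_m(z),\qquad S_{m+1}^{-1}A_mS_m=(\Lambda_m\oplus\Xi_m)+B_m .$$
Here $\Sigma_0$ is a $p\times p$ diagonal matrix of signs, $\Lambda_m$ is diagonal, and $\sum\|B_m\|^2$ is small. The blocks $\Lambda_m,\Xi_m$ are uniformly close to constant matrices $\Lambda,\Xi$, where $\Lambda$ is unitary and $\Xi$ has no unimodular eigenvalue.

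The graphs of matrices $P_m$ form an invariant family if, in block notation,
$$P_{m+1}(\Lambda_m+B_m^{11}+B_m^{12}P_m)=B_m^{21}+(\Xi_m+B_m^{22})P_m .$$
Extend the coefficients to $m<m_0$ by $\Lambda,\Xi$ and $B_m=0$. The operator $(P_m)\mapsto(P_{m+1}\Lambda-\Xi P_m)$ is inverted by convolution with an exponentially decaying kernel. So the contraction principle gives a holomorphic solution with $\sum\|P_m\|^2$ small. Put
$$C_m(z)=\big(1+\Sigma_0P_m(\bar z)^*\Sigma_m(z)P_m(z)\big)^{-1/2}.$$
On the invariant graphs the recursion is conjugate to the one with matrices
$$C_{m+1}^{-1}(\Lambda_m+B^{11}_m+B^{12}_mP_m)C_m .$$
For real $z$ these preserve $\Sigma_0$, so they lie in an admissible group. They differ from $\Lambda_m$ by a square summable sequence.

If $p\leq1$ we are done. Otherwise Theorem \ref{model} applies after rescaling the disc and increasing $m_0$. For almost every $\lambda$ near $\lambda_0$ it gives $\rho(T_{(s,t]})\to0$ as $s,t\to\infty$. Thus the products and their inverses are bounded. \qed

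\section{Triangular factorizations of the transfer matrices}

From now on we are in the setting of Theorem \ref{model}. Constants, including those implicit in $O$ and $\lesssim$, depend only on $G$ and $\kappa$. The number $\delta_0$ is a sufficiently small such constant, and all $\beta_m\leq\delta_0$. Let $\Omega$ be the closed triangle with vertices $-1,1,i$.

\begin{definition}
An interval $I$ is $\delta$-small at $z=\xi+iy\in\Omega$ if $\beta_m\leq\delta$ for all $m\in I$, and $\rho(T_J(\xi))\leq\delta$ for all intervals $J\subseteq I$ with $y|J|\leq1$.
\end{definition}

This property passes to subintervals. The singleton $\{m\}$ is $\beta_m$-small at every point.

\begin{lemma}\label{perturb}
Let $J$ be $\delta$-small at $\xi\in[-1,1]$, with $\delta\leq\delta_0$. If $|z|\leq1$ and $|J||z-\xi|\leq1$, then
$$T_J(z)=T_J(\xi)\Big(\prod_{m\in J}\Lambda_m(\xi)^{-1}\Lambda_m(z)+O(\delta|J||z-\xi|)\Big).$$
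In particular, $|\rho(T_J(z))-\rho(T_J(\xi))|\lesssim\delta|J||z-\xi|$ if $z$ is real.
\end{lemma}

\begin{proof}
Let $J=(s,t]$ and $S_m=T_{(s,m-1]}(\xi)$. Then $T_J(\xi)^{-1}T_J(z)$ is the ordered product of the matrices $S_m^{-1}A_m(\xi)^{-1}A_m(z)S_m$. Put $E_m=\Lambda_m(\xi)^{-1}\Lambda_m(z)=1+O(|z-\xi|)$. By Cauchy's estimate, $A_m(\xi)^{-1}A_m(z)=E_m+O(\delta|z-\xi|)$. The matrix $S_m$ is within $O(\delta)$ of $K$, which commutes with $E_m$. So each factor is $E_m+O(\delta|z-\xi|)$, and it remains to multiply them.
\end{proof}

We also use the adjoint system $T_I^\dagger(z):=(T_I(\bar z)^*)^{-1}$. It is multiplicative in the same order as $T_I$, and its one-step matrices are $\Lambda_m+O(\beta_m)$. When the leading principal minors do not vanish there are unique factorizations
$$T_I=(1+L)\Delta(1+U),\qquad T_I^\dagger=(1+L^\dagger)\Delta^\dagger(1+U^\dagger),$$
with $L,L^\dagger$ strictly lower triangular, $U,U^\dagger$ strictly upper triangular and $\Delta,\Delta^\dagger$ diagonal. We arrange their entries into a column vector, a row vector and a diagonal matrix, all of size $n(n-1)$:
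$$\bu_I=(U_{ij},U^\dagger_{ij})_{i<j},\qquad\bl_I=-(L^\dagger_{ji},L_{ji})_{i<j},\qquad\Theta_I=\diag(\Delta_j/\Delta_i,\ \Delta_j/\Delta_i)_{i<j}.$$
These are meromorphic in $z$, and holomorphic wherever the factorizations exist.

\begin{lemma}\label{factor}
Let $I=(s,t]$ be $\delta$-small at $z=\xi+iy$, with $\delta\leq\delta_0$. Then both factorizations exist at $z$, and the following hold there.

{\rm (i)} $|\bu_I|+|\bl_I|\lesssim\delta$ and $\|\Theta_I\|\leq e^{C\delta-cy|I|}$.

{\rm (ii)} $|\bu_I|\lesssim\sum_{m\in I}e^{-cy(m-s)}\beta_m$ and $|\bl_I|\lesssim\sum_{m\in I}e^{-cy(t-m)}\beta_m$.

{\rm (iii)} If $I'=(s,x]$ and $I''=(x,t]$, then up to errors $O(\delta^2)$,
$$\bu_I=\bu_{I'}+\Theta_{I'}\bu_{I''},\qquad\bl_I=\bl_{I'}\Theta_{I''}+\bl_{I''},\qquad\Theta_I=\Theta_{I'}\Theta_{I''}.$$

{\rm (iv)} If $y=0$, then
$$\Theta_I^*\Theta_I=1+O(\delta),\qquad\bl_I=\bu_I^*\Theta_I+O(\delta^2),\qquad\rho(T_I)\lesssim|\bu_I|+\delta^2 .$$
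\end{lemma}

\begin{proof}
Suppose that $T'$ and $T''$ are factorized, with $L'$ and $U''$ small. Write
$$(1+U'')(1+L')=(1+\widetilde L)\widetilde\Delta(1+\widetilde U).$$
The matrices $\widetilde L-L'$, $\widetilde U-U''$ and $\widetilde\Delta-1$ are analytic in $(L',U'')$ and vanish when either argument does. So they are $O(|L'||U''|)$, where $|\cdot|$ is the Hilbert--Schmidt norm. The product $T''T'$ has the factorization
\begin{equation}\label{compose}
\begin{gathered}
1+L=(1+L'')(1+\Delta''\widetilde L\Delta''^{-1}),\qquad\Delta=\Delta''\widetilde\Delta\Delta',\\
1+U=(1+\Delta'^{-1}\widetilde U\Delta')(1+U').
\end{gathered}
\end{equation}
Both conjugations in (\ref{compose}) multiply entries by ratios of the form $\Delta_j/\Delta_i$ with $i<j$.

If $y|I|\leq1$, regard $I$ as a single block. Otherwise split it into blocks $J$ with $1/4\leq y|J|\leq1$. In both cases there are $r\leq1+4y|I|$ blocks. Lemma \ref{perturb}, applied at $z$ and at $\bar z$, shows that $T_J(z)$ and $T_J^\dagger(z)$ are both equal to $\Gamma_J+O(\delta)$, for one diagonal matrix $\Gamma_J$ with $\Gamma_J^{\pm1}=O(1)$. By (\ref{twist}),
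$$|\Gamma_{J,j}/\Gamma_{J,i}|\leq e^{-\kappa y|J|}\qquad(i<j).$$
So each block has a factorization with $L,U=O(\delta)$ and $\Delta=\Gamma_J(1+O(\delta))$.

Adjoin the blocks from left to right. By (\ref{compose}), each step gives $|L|\leq C\delta+e^{-\kappa/8}|L'|$, so $L$ stays $O(\delta)$. Hence $\Delta=e^{O(r\delta)}\prod\Gamma_J$ entrywise, which gives the bound for $\Theta_I$. The $a$-th block multiplies $1+U$ by $1+O(\delta e^{-ca})$, so $U=O(\delta)$. The same holds for the adjoint system, and (i) follows. We also obtain
\begin{equation}\label{same}
|\Delta_j/\Delta_i-\Delta^\dagger_j/\Delta^\dagger_i|\lesssim r\delta\,e^{Cr\delta-\kappa y|I|}\lesssim\delta\qquad(i<j).
\end{equation}

Since (i) holds for all subintervals, (\ref{compose}) and (\ref{same}) give (iii). For (ii), use (\ref{compose}) to adjoin single indices, on the right for $\bu_I$ and on the left for $\bl_I$.

Let $y=0$. Then $\Delta$ and $\Delta^\dagger$ are within $O(\delta)$ of one element of $K$. Comparing the entries below the diagonal in
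$$(1+L^\dagger)\Delta^\dagger(1+U^\dagger)=(1+L^*)^{-1}(\Delta^*)^{-1}(1+U^*)^{-1}$$
gives $-L^\dagger_{ji}=\overline{U_{ij}}\,\Delta_j/\Delta_i+O(\delta^2)$. The same holds with the two systems exchanged. This proves the first two claims of (iv), and shows that the off-diagonal part of $T_I$ is $O(|\bu_I|+\delta^2)$.

As $G$ is closed and $K$ is compact, an element of $G$ close to $K$ is close to $G\cap K$. Thus $T_I=ke^Y$ with $k\in G\cap K$ and $Y$ small in the Lie algebra of $G$. Let $Y_0$ and $Y_1$ be the diagonal and off-diagonal parts of $Y$. Then
$$e^Y=e^{Y_0}+Y_1+O(|Y||Y_1|),$$
and $e^{Y_0}\in K$ by admissibility. So $\rho(T_I)\lesssim|Y_1|$, and $|Y_1|$ is comparable to the off-diagonal part of $T_I$.
\end{proof}

This was the only use of admissibility. For adjacent intervals define the meromorphic function
$$X(I',I''):=\bl_{I'}\bu_{I''}.$$
If $I_1,I_2,I_3$ are consecutive and their union is $\delta$-small at $z$, then (iii) gives
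\begin{equation}\label{assoc}
X(I_1,I_2)+X(I_1\cup I_2,I_3)=X(I_2,I_3)+X(I_1,I_2\cup I_3)+O(\delta^3).
\end{equation}
If $I'\cup I''$ is $\delta$-small at a real point, then (iii) and (iv) give there
\begin{equation}\label{pyth}
|\bu_{I'\cup I''}|^2=|\bu_{I'}|^2+|\bu_{I''}|^2+2\Re X(I',I'')+O(\delta^3).
\end{equation}

\section{Proof of Theorem \ref{model}}

By monotone convergence we may assume that the index set is a finite interval $(0,M]$. We may also assume that all $\beta_m$ are positive. We will take $\delta_*=R^{-14}$, where $R$ is a large integer depending only on $G$ and $\kappa$. Until $R$ is fixed at the end of this section, all constants are independent of it.

Let $Z_t$ be Brownian motion started at $i/2$, let $\tau$ be its exit time from $\Omega$, and let $\nu$ be the law of $Z_\tau$. By the Schwarz--Christoffel formula,
\begin{equation}\label{nu}
d\nu(z)\sim|z-1|^3|z+1|^3|z-i|\,|dz|\qquad\text{on }\partial\Omega .
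\end{equation}
Put
$$\BB:=\sum_m\beta_m^2,\qquad\JJ:=\BB+\sup_{0<\delta\leq\delta_*}\delta^2\int_{-1}^1\NN_\delta\,d\nu .$$
The quantity $\JJ$ is finite because $\NN_\delta\leq M$. It is enough to bound it by a multiple of $\BB$. Call an index $m$ \emph{$\delta$-large} if $\beta_m>\delta$. There are at most $\delta^{-2}\BB$ such indices.

The first lemma says where cuts are needed.

\begin{lemma}\label{select}
For each $\delta\leq\delta_*$ there is a finite family $\RR_\delta$ of pairs $(J,\omega)$, where $J$ is an interval of at least two indices and $\omega\subseteq[-1,1]$ is a dyadic interval with $|J||\omega|\sim1$, such that:

{\rm (1)} $\sum_{(J,\omega)\in\RR_\delta}\nu(\omega)\leq4\delta^{-2}\JJ$.

{\rm (2)} Let $z\in\Omega\setminus\{\pm1\}$. Suppose that $I$ contains no $\delta$-large index, and contains no $J$ for which $(J,\omega)\in\RR_\delta$ and $z\in\omega\times[0,1/|J|]$. Then $I$ is $8\delta$-small at $z$.
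\end{lemma}

\begin{proof}
Fix a small constant $c_1$ and a point $\lambda\in(-1,1)$. For each $J$ let $\omega_J$ be the dyadic interval containing $\lambda$ with $c_1/2<|J||\omega_J|\leq c_1$, and let $\xi_J$ be its centre. Go through the intervals $J$ without $\delta$-large indices, in a fixed order of nondecreasing length. Select $J$ if it is disjoint from those already selected and $\rho(T_J(\xi_J))>\delta$. This decision depends on $\lambda$ only through $\omega_J$, and singletons are never selected. Let $\RR_\delta$ consist of the pairs $(J,\omega_J)$ selected for some $\lambda$.

We claim the following. If $J$ has no $\delta$-large index, and $\rho(T_{J'}(\xi_{J'}))\leq\delta$ for all proper subintervals $J'$, then $J$ is $3\delta$-small at $\lambda$ and
$$|\rho(T_J(\lambda))-\rho(T_J(\xi_J))|\leq\delta/2 .$$
Indeed, by induction on the length, $\rho(T_{J'}(\lambda))\leq3\delta/2$ for the proper subintervals. Subadditivity then shows that $J$ is $3\delta$-small at $\lambda$; for a singleton this is immediate. The inequality follows from Lemma \ref{perturb} if $c_1$ is small.

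The claim applies to each selected $J$. So these disjoint intervals are $3\delta$-small at $\lambda$ and have $\rho(T_J(\lambda))>\delta/2$. Their number is at most $\NN_{\delta/2}(\lambda)$, and (1) follows by integration.

For (2), take $\lambda=\Re z$ and $I_1\subseteq I$ with $|I_1|\Im z\leq1$. Then $I_1$ contains no interval selected for $\lambda$. It therefore consists of parts of at most two selected intervals and of an interval disjoint from all of them. By the claim, $\rho(T_{I_1}(\lambda))\leq3\delta+3\delta+3\delta/2$.
\end{proof}

A \emph{cut} is an integer $0<x<M$. It lies \emph{inside} $(s,t]$ if $s<x<t$. A set of cuts divides $(0,M]$ into \emph{pieces}. Given vectors $g_s,g_t$ attached to the ends of $I=(s,t]$, we define the corrected increment
$$\bv_I:=\bu_I+\Theta_Ig_t-g_s .$$
The next lemma replaces the orthogonality of the Walsh model. Its proof is postponed to the last section.

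\begin{lemma}\label{bessel}
Let $\delta\leq\delta_*$. There are a random set of cuts $\PP$ and random vectors $g_x$, $x\in\PP\cup\{0,M\}$, with
$$\E\,\#\PP\lesssim\delta^{-2}\JJ,\qquad|g_x|\lesssim R\delta ,$$
such that almost surely every piece with at least two indices is $8\delta$-small at $Z_\tau$, and
\begin{equation}\label{besselineq}
\E\Big[1_{Z_\tau\in\R}\sum_{I\ {\rm piece\ of}\ \PP}|\bv_I(Z_\tau)|^2\Big]\lesssim\BB+R^{-6}\JJ .
\end{equation}
\end{lemma}

Assuming this, we finish the proof. Suppose that $\lambda=Z_\tau$ is real. Let $J$ be an interval with no $\delta$-large index and with fewer than $R^3$ cuts inside it. It consists of at most two incomplete pieces, each with $\rho\leq8\delta$, and a union $I$ of at most $R^3$ consecutive pieces $I_a$. The interval $I$ is $8R^3\delta$-small at $\lambda$. By Lemma \ref{factor}(iii), adjacent unions of these pieces satisfy
$$\bv_{I'\cup I''}=\bv_{I'}+\Theta_{I'}\bv_{I''}+O(R^6\delta^2),\qquad\|\Theta_{I'}\|\leq2 .$$
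Adjoining the pieces one at a time gives
$$|\bu_I|\lesssim\sum_a|\bv_{I_a}|+R\delta+R^9\delta^2 .$$
By Lemma \ref{factor}(iv) and $\delta\leq R^{-14}$, we get $\rho(T_J(\lambda))\lesssim\sum_a|\bv_{I_a}|+R\delta$.

So for a suitable constant $C_1\geq1$, the inequality $\rho(T_J(\lambda))>C_1R\delta$ implies $\sum_a|\bv_{I_a}|\geq\delta$, and hence $\sum_a|\bv_{I_a}|^2\geq R^{-3}\delta^2$. Counting also the intervals which contain a $\delta$-large index or at least $R^3$ cuts, we find
$$\NN_{C_1R\delta}(\lambda)\leq\delta^{-2}\BB+R^{-3}\,\#\PP+R^3\delta^{-2}\sum_I|\bv_I(\lambda)|^2 .$$
Taking expectations,
$$(C_1R\delta)^2\int_{-1}^1\NN_{C_1R\delta}\,d\nu\lesssim R^5\BB+R^{-1}\JJ\qquad(0<\delta\leq\delta_*).$$
Thus $\JJ\lesssim R^5\BB+R^{-1}\JJ$. We fix $R$ so large that the last term can be absorbed, and Theorem \ref{model} follows from (\ref{nu}). \qed

\section{Proof of Lemma \ref{bessel}}

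Put $H=R^8$ and $\delta_k=2^{-k}\delta$. Choose $k_*\geq1$ with $\delta_{k_*}<\min_m\beta_m$. We will construct sets of cuts
$$\PP_0\subseteq\PP_1\subseteq\dots\subseteq\PP_{k_*}$$
which grow with time and are adapted to the Brownian motion. The set $\PP$ will be the final value of $\PP_0$. The finer sets serve only to sum the cubic errors.

\step{The stopping times.}
For $(J,\omega)\in\RR_{\delta_k}$ put $h=1/(R|J|)$ and consider the closed set
$$Q=\big(3\overline\omega\times[0,2/|J|]\big)\cup\big(5\overline\omega\times[h,2/|J|]\big),$$
where the dilations are concentric. The pair is \emph{activated} at the first time $t\leq\tau$ with $Z_t\in Q$. The activation is \emph{low} if $\Im Z_t<h$ at that time. We claim that
\begin{equation}\label{prob}
\mathbb P(\text{activation})\lesssim\nu(\omega),\qquad\mathbb P(\text{low activation})\lesssim e^{-cR}\nu(\omega).
\end{equation}

Indeed, from any point of $\Omega$ within distance $O(|\omega|)$ of $\omega$, the path exits within distance $O(|\omega|)$ of $\omega$ with probability bounded below. By (\ref{nu}), that part of $\partial\Omega$ has measure $O(\nu(\omega))$. By the strong Markov property, the path comes this close to $\omega$ with probability $O(\nu(\omega))$. This gives the first bound.

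The path starts above height $h$. So before a low activation it must reach one of the two segments $\partial(4\omega)\times[0,h]$. After its first visit there, it must travel a horizontal distance $|\omega|/2\sim Rh$ without leaving the strip $0<y<h$, since touching the top would activate the pair. This has conditional probability $O(e^{-cR})$, which gives the second bound.

\step{The partitions.}
A cut is \emph{requested at level $k$} in two situations.
\begin{itemize}
\item At time $0$ we request the cuts at the ends of each $\delta_k$-large singleton.
\item When $(J,\omega)\in\RR_{\delta_k}$ is activated, and $\PP_k$ has no cut inside $J$, we request the cut which leaves $\lceil|J|/2\rceil$ indices of $J$ on its right.
\end{itemize}
We start from empty sets, and we treat simultaneous events one by one in a fixed order. A request is served by adding the cut successively to those of $\PP_{k_*},\PP_{k_*-1},\dots,\PP_k$ which do not yet contain it.

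After every single addition we rebalance. If a piece of some $\PP_j$ has $2H+1$ cuts of $\PP_{j+1}$ inside it, we add the middle one to $\PP_j$, and we repeat this at level $j-1$ if necessary. Such additions are called \emph{balancing cuts}. A piece of $\PP_j$ is thus always a union of at most $2H+2$ pieces of $\PP_{j+1}$, its \emph{sons}.

Once time $0$ has been dealt with, the pieces of $\PP_{k_*}$ are singletons. From then on we also have:
\begin{equation}\label{inv}
\text{each piece of $\PP_k$ with at least two indices is $8\delta_k$-small at $Z_t$.}
\end{equation}
This follows from Lemma \ref{select}(2). At a time $t>0$ it holds already before the additions made at that time. For if $Z_t\in\omega\times[0,1/|J|]$, then by continuity the pair $(J,\omega)$ was activated strictly earlier.

Let $a_k$ be the total number of requests at level $k$, and let $n_k$ be the final cardinality of $\PP_k$, with $n_{k_*+1}=0$. By (\ref{prob}) and Lemma \ref{select}(1), $\E a_k\lesssim\delta_k^{-2}\JJ$.

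To count the balancing cuts at level $k$, let $r(I)$ be the number of cuts of $\PP_{k+1}$ inside a piece $I$ of $\PP_k$. The sum $\sum_I(r(I)-H)_+$ grows by at most $1$ when $\PP_{k+1}$ gains a cut. It does not grow when $\PP_k$ gains a cut, and it drops by $H+1$ at a balancing cut. So there are at most $n_{k+1}/H$ balancing cuts at level $k$, and
$$n_k\leq a_0+\dots+a_k+n_{k+1}/H .$$
Multiply by $\delta_k^3$ and sum. Since $H\geq16$ the last term is absorbed, and we obtain
\begin{equation}\label{count}
\E\sum_k\delta_k^3n_k\lesssim\delta\JJ ,\qquad\text{in particular}\qquad\E(n_0+n_1)\lesssim\delta^{-2}\JJ .
\end{equation}

\step{The correcting vectors.}
Put $g_x=0$ for $x=0$, for $x=M$, and for the cuts made at time $0$. Suppose that at a later time, when the path is at $z=\xi+iy$, a cut $x$ is added to $\PP_0$ and splits the piece $I=(s,t]$ into $I'=(s,x]$ and $I''=(x,t]$. Call the cut \emph{good} if $y|I''|\geq1/(2R)$, and \emph{bad} otherwise. Define
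\begin{equation}\label{gdef}
g_x:=\bu_{I''}(z)+\Theta_{I''}(z)g_t\quad\text{if $x$ is good},\qquad g_x:=0\quad\text{if $x$ is bad}.
\end{equation}
The vector $g_x$ is never changed afterwards. For a good cut, Lemma \ref{factor}(i) gives
$$|g_x|\leq C\delta+(1-c/R)|g_t| .$$
By induction, $|g_x|\lesssim R\delta$ for all $x$.

A cut requested at level $0$ at a positive time is good, unless the activation was low or a balancing cut entered $\PP_0$ while the request was being served. So the number $b$ of bad cuts is at most the number of low activations in $\RR_\delta$ plus twice the number of balancing cuts at level $0$. Hence
\begin{equation}\label{bad}
\E b\lesssim(e^{-cR}+H^{-1})\,\delta^{-2}\JJ\lesssim R^{-8}\delta^{-2}\JJ .
\end{equation}

\step{The harmonic function.}
For a piece $I$ of $\PP_k$, $k<k_*$, with sons $I_1,\dots,I_r$ from left to right, put
$$w(I):=\sum_{a=2}^rX(I_1\cup\dots\cup I_{a-1},\,I_a).$$
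Let $W$ be the sum of $w(I)$ over all levels $k<k_*$ and all pieces at each level. For a piece $I=(s,t]$ of $\PP_0$ put
$$V_I:=|g_s|^2+|g_t|^2+2\Re\big(\bl_Ig_t-g_s^*(\bu_I+\Theta_Ig_t)\big).$$
This vanishes when $g_s=g_t=0$. That is the case for $\delta$-large singletons, and for all but at most $2n_0$ pieces. Finally put
$$\Phi:=2\Re W+\sum_IV_I .$$

Between consecutive activation times, $\Phi$ is the real part of a meromorphic function which is determined at the first of these two times. By (\ref{inv}) and Lemma \ref{factor}, it is regular along the path, and it is bounded there by a deterministic constant. The number of activation times is also bounded deterministically. Optional stopping therefore gives
\begin{equation}\label{mart}
\E\,\Phi(Z_\tau)=\Phi(Z_0)+\E\sum(\text{changes of $\Phi$}).
\end{equation}
Here $\Phi(Z_0)$ is computed after the additions at time $0$. The sum runs over all later additions, and each change is evaluated at the current position of the path.

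\step{Estimates for the changes of $\Phi$.}
Suppose that a cut of $\PP_{k+1}$ is added to $\PP_k$ and splits $I$ into $I'$ and $I''$. Apply (\ref{assoc}) once for each son of $I''$ after the first. The resulting sum telescopes, and
$$w(I)=w(I')+w(I'')+X(I',I'')+O(H\delta_k^3).$$
If $k\geq1$, the piece of $\PP_{k-1}$ containing $I$ has one son replaced by two. By (\ref{assoc}), its value of $w$ increases by $X(I',I'')+O(\delta_k^3)$. The main terms cancel, and $\Phi$ changes by $O(H\delta_k^3)$.

If $k=0$, then $W$ changes by $-\bl_{I'}\bu_{I''}+O(H\delta^3)$, and $V_I$ is replaced by $V_{I'}+V_{I''}$. Expanding $\bu_I$, $\bl_I$ and $\Theta_I$ by Lemma \ref{factor}(iii), we find that $\Phi$ changes by
$$2\Re\Big[\big(\bl_{I'}+g_x^*-g_s^*\Theta_{I'}\big)\big(g_x-\bu_{I''}-\Theta_{I''}g_t\big)\Big]+O(H\delta^3).$$
By the choice (\ref{gdef}), the main term vanishes for a good cut. For a bad cut it is $O(R^2\delta^2)$. From (\ref{count}), (\ref{bad}) and $H\delta\leq R^{-6}$ we conclude that
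\begin{equation}\label{changes}
\E\sum|\text{changes of $\Phi$}|\lesssim H\delta\JJ+R^2\delta^2\,\E b\lesssim R^{-6}\JJ .
\end{equation}

\step{Estimates away from the real axis.}
Let the path be at height $y>0$. Each cut $x\notin\PP_0$ contributes exactly one term to $W$, and this term involves two intervals which meet at $x$. By Lemma \ref{factor}(ii) and Young's inequality,
$$|W|\lesssim\sum_x\Big(\sum_me^{-cy|m-x|}\beta_m\Big)^2\lesssim y^{-2}\BB .$$
At time $0$ we have $y=1/2$ and all $V_I$ vanish, so
\begin{equation}\label{start}
|\Phi(Z_0)|\lesssim\BB .
\end{equation}

If $V_I\neq0$, then $\|\Theta_I\|\leq1-cy+C\delta$, and therefore
\begin{align*}
V_I&\geq(cy-C\delta)(|g_s|^2+|g_t|^2)-2|\bl_I||g_t|-2|\bu_I||g_s|\\
&\geq-Cy^{-1}(|\bl_I|^2+|\bu_I|^2)-CR^2\delta^3 .
\end{align*}
By Lemma \ref{factor}(ii) and Cauchy--Schwarz, $|\bl_I|^2+|\bu_I|^2\lesssim y^{-1}\sum_{m\in I}\beta_m^2$. Thus $\Phi\geq-Cy^{-2}\BB-CR^2\delta^3n_0$. By (\ref{nu}), the function $y^{-2}$ is $\nu$-integrable on the two slanted sides of $\Omega$. Using (\ref{count}) we get
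\begin{equation}\label{sides}
\E\big[1_{Z_\tau\notin\R}\,\Phi(Z_\tau)\big]\geq-C\BB-CR^{-6}\JJ .
\end{equation}

\step{Estimates on the real axis.}
Combining (\ref{mart}), (\ref{changes}), (\ref{start}) and (\ref{sides}), we obtain
\begin{equation}\label{real}
\E\big[1_{Z_\tau\in\R}\,\Phi(Z_\tau)\big]\leq C\BB+CR^{-6}\JJ .
\end{equation}
Suppose that $Z_\tau$ is real. By (\ref{inv}) and (\ref{pyth}), a piece $I$ of $\PP_k$ with sons $I_1,\dots,I_r$ satisfies
$$|\bu_I|^2=\sum_{a=1}^r|\bu_{I_a}|^2+2\Re w(I)+O\big((r-1)\delta_k^3\big).$$
When we sum over all pieces and levels, the squares telescope down to the singletons, for which $|\bu_{\{m\}}|\lesssim\beta_m$.

Moreover, Lemma \ref{factor}(iv) shows that the pieces of $\PP_0$ satisfy
$$|\bv_I|^2=|\bu_I|^2+V_I+O(R^2\delta^3),$$
with no error when $g_s=g_t=0$. Altogether,
$$\sum_{I\ {\rm piece\ of}\ \PP_0}|\bv_I(Z_\tau)|^2\leq\Phi(Z_\tau)+C\BB+CR^2\sum_k\delta_k^3n_k .$$
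Taking expectations and using (\ref{real}) and (\ref{count}) gives (\ref{besselineq}). The other assertions of the lemma were established in (\ref{inv}), in (\ref{count}) and after (\ref{gdef}). \qed

\end{document}
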